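\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\def\C{\mathbb C}\def\O{\mathcal O}\def\cP{\mathcal P}\def\cN{\mathcal N}
\def\cQ{\mathcal Q}\def\cB{\mathcal B}\def\cL{\mathcal L}\def\cY{\mathcal Y}
\def\Si{\Sigma}\def\Om{\Omega}\def\om{\omega}\def\la{\lambda}\def\ep{\epsilon}
\def\reg{{\rm reg}}\def\red{{\rm red}}

\begin{document}
\title{Irreducible Components of the Kuranishi Spaces of\\ Singular Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
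\maketitle

\begin{abstract}
Let $X$ be a projective Calabi--Yau threefold whose singularities are of the form $xy=f(z,t)$, where $f$ need not be reduced. The singularities of $X$ may be non-isolated and its deformations may be obstructed. We prove that every irreducible component of its Kuranishi space is nevertheless smooth, and is determined by a linear space of local periods. The components are smooth also for weak Fano threefolds with these singularities. We show by an example that for more general canonical hypersurface singularities a smoothing component need not even be normal.
\end{abstract}

\section{Introduction}
This paper is about what remains of the Bogomolov--Tian--Todorov theorem \cite{Tian,Tod} when the deformations of a singular Calabi--Yau threefold are obstructed. Our terminology is as follows.

\begin{dfn}
A {\it Calabi--Yau threefold} is a normal complex projective threefold $X$ with canonical singularities, $\om_X\cong\O_X$ and $H^1(X,\O_X)=0$. A threefold has {\it $cA$ singularities} if each of its singular points is analytically of the form $xy=f(z,t)$ with $f\ne0$. Irreducible components are always given the reduced structure.
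\end{dfn}

The Kuranishi space $\Def(X)$ is smooth if the singularities of $X$ are isolated complete intersections \cite{Nam}. For other singularities Gross \cite{Gr2} proved that the obstructions come from a neighbourhood of the singular locus. Imagi \cite{Im1} and Friedman \cite{Fr25} extended these results to isolated singularities in higher dimensions; see \cite{Ten,Im2} for applications to smoothing. Non-isolated singularities are allowed in \cite{FL}, but under a condition which in dimension three leaves only ordinary double points.

Curves of singularities behave differently. Gross \cite{Gr1} found a Calabi--Yau threefold with $cA$ singularities along a rational curve whose Kuranishi space is reducible. He then asked what can be said about the components of $\Def(X)$, and in particular about their dimensions \cite[Introduction]{Gr2}. The results above say where the obstructions are, but not what the obstructed space looks like. We prove

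\begin{thm}\label{main1}
Let $X$ be a Calabi--Yau threefold with $cA$ singularities. Then every irreducible component of $\Def(X)$ is smooth. More generally, if a finite group $G$ acts on $X$ then every irreducible component of $\Def(X)^G$ is smooth.
\end{thm}

There is no hypothesis on the curves in the singular locus, on the way they meet, on the multiplicities of the factors of $f$, or on the class group of $X$.

The components are distinguished by periods. Let $H$ be the direct sum, over $p\in X$, of the complexified analytic local class groups $\Cl(X,p)\otimes\C$. It has finite dimension. Let $R\subseteq H^*$ be the annihilator of the global Weil divisors. For ordinary double points $R$ is the space of relations among the exceptional curves which appears in Friedman's smoothing criterion \cite{Fr86}. Integrating a relative volume form over the links of local divisors gives a map $r:\Def(X)\to R$ of formal germs (\S\ref{s:per}). We say that a formal subgerm $W$ {\it spans} a linear subspace $V$ if $V$ is the smallest linear subspace through which $r|_W$ factors.

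\begin{thm}\label{main2}
Let $X$ be as in Theorem \ref{main1} and let $V\subseteq R$ be spanned by some irreducible subgerm of $\Def(X)$. Then there is a largest irreducible subgerm $\Def_V(X)$ spanning $V$. It is smooth, and $r:\Def_V(X)\to V$ is a submersion. In particular, distinct irreducible components of $\Def(X)$ span distinct subspaces of $R$.
\end{thm}

A finite procedure of linear algebra (Definition \ref{d:red}) decides which $V$ occur. It also gives $\dim\Def_V(X)$ up to an additive constant independent of $V$; see Theorem \ref{t:complete}. The equivariant part of Theorem \ref{main1} implies

\begin{cor}\label{fano}
Let $Y$ be a projective threefold with $cA$ singularities and with $-K_Y$ nef and big. Then every irreducible component of $\Def(Y)$ is smooth.
\end{cor}

Gorenstein terminal Fano threefolds are unobstructed \cite{NamF}, whereas Fano threefolds with canonical singularities need not be \cite{KP}. Finally, some restriction on the singularities is necessary in Theorem \ref{main1}.

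\begin{thm}\label{main3}
There is a Calabi--Yau threefold $X$ with canonical hypersurface singularities such that $\Def(X)$ has a smoothing component which is not normal.
\end{thm}

The proof of Theorems \ref{main1} and \ref{main2} goes as follows. We glue the plane curves $f=0$ into a divisor $\Si$, the spectral curve, on a formal symplectic surface. The obstructions come from the $(-2)$-curves on which $\Si$ is negative. Along a given component of $\Def(X)$ such a curve either deforms, and we subtract it from $\Si$, or does not, and we flop it. After finitely many steps $\Si$ is nef, and its deformations are then unobstructed.

In \S\S\ref{s:spec}--\ref{s:compl} we carry this out for spectral curves. In \S\ref{s:conic} we attach a spectral curve to the Kuranishi family of $X$. The difficulty is that the local $\C^*$ actions on $xy=f$ do not glue; we show that they do so up to automorphisms which extend to every deformation. In \S\ref{s:per} we pass back from spectral curves to deformations of $X$. The main results are proved in \S\ref{s:pf} and \S\ref{s:ex}, and \S\ref{s:rmk} contains an example.

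The correspondence between threefolds $xy=f$ and spectral curves is well known for non-compact threefolds with a global conic fibration \cite{DDP}, \cite[\S8.8]{KS}. The flop is the elementary modification of \cite{BR}. Our two steps are modelled on Crawley-Boevey's use of reflection functors \cite{CB}, and the answer was suggested by the description of Higgs branches in gauge theory \cite{APS,BKKM}. The use of periods to compute the global obstruction follows the spirit of \cite{Fr86,Im1}.

\section{Spectral Curves}\label{s:spec}
Throughout, $A$ is an Artin local $\C$-algebra and $A'\to A$ a small extension with one-dimensional kernel $I$. An object over a complete local ring is a compatible system of objects over its Artin quotients. Power series rings and Laurent series rings have their usual topologies. Homomorphisms, derivations and forms are continuous and relative to $A$.

\begin{dfn}
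Fix a reduced projective curve $C=\bigcup C_i$ with planar singularities, and a finite set $P\subset C$ which contains the singular points and meets every $C_i$. Put $C_i^\circ:=C_i\setminus P$ and $\O_i:=\O(C_i^\circ)[[z]]$. For $p\in P$ write $\widehat\O_{C,p}$ as a quotient of $\O_p:=\C[[z,t]]$.

A {\it branch} $b$ is a branch of $C$ at a point $p\in P$. It lies on some $C_i$ and has a fraction field $K_b\cong\C((t))$. We denote by $\O_b\cong K_b[[z]]$ the completed localization of $\O_p$ along $b$.

Fix also units $u_i\in\O(C_i^\circ)$ and square roots $\ep_b\in K_b$ of $u_i$ for all $b\subset C_i$. If $u_i$ is a square we take $u_i=1$ and call $C_i$ {\it split}; then $\ep_b=\pm1$.
\end{dfn}

\begin{dfn}
A {\it symplectic surface} $S_A$ over $A$ consists of
\begin{itemize}
\item[(i)] nowhere-vanishing $2$-forms $\om_p$ on $\O_p\otimes A$ and $\om_i$ on $\O_i\otimes A$;
\item[(ii)] isomorphisms $h_b:K_b[[z]]\otimes A\to\O_b\otimes A$ which induce the identity of $K_b$ and take $\ep_b^{-1}\om_i$ to $\om_p$.
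\end{itemize}
Let $N=(N_i)$ be non-negative integers, and write $N_b:=N_i$ for $b\subset C_i$. A {\it spectral curve} $\Si_A$ of multiplicity $N$ is a symplectic surface together with principal ideals $(f_p)\subset\O_p\otimes A$ and $(f_i)\subset\O_i\otimes A$ which correspond under the $h_b$ and which modulo $\mathfrak m_A$ define $\Si:=\sum N_iC_i$. We allow $N_i=0$ only when $C_i$ is a smooth rational curve.
\end{dfn}

\begin{rmk}
We call $\O_p,\O_i$ the charts and $\O_b$ the overlaps. Formal gluing of coherent sheaves on $C$, applied to the graded pieces of the $C$-adic filtration, shows that the charts glue to a formal scheme $S_A$ smooth over $A$. In it $\Si_A$ is a proper relative Cartier divisor. Coherent cohomology is computed by the two-term complex from the charts to the overlaps.

The $2$-forms glue to a form $\om$ on an \'etale double cover of $S_A$, which we call the {\it orientation cover}. So the canonical bundle $K_S$ has degree zero on every $C_i$, and $C_i^2=2p_a(C_i)-2$. We fix the surface $S$ over $\C$ and consider only its deformations.
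\end{rmk}

For a $2$-form on $\O_b[z^{-1}]\otimes A$ let $\Res_b\in A$ be the coefficient of $d\log z\wedge d\log t$. This is the de Rham class of the form, so it does not depend on the coordinates. If a form on a chart has poles only along $C$ then the sum of its residues, over the branches of that chart, is zero. For $\O_i$ this is the residue theorem, and for $\O_p$ it is the reciprocity law of \cite{Par}.

\begin{dfn}
Write $\om_p=d\theta_p$ and $\om_i=d\theta_i$; the latter is possible because $C_i^\circ$ is an affine curve. If $C_i$ is split then on each of its overlaps $\theta_p-\ep_b\theta_i$ is the sum of an exact form and $c_b\,d\log t$, with $c_b\in A$. Put
\[
r_b:=\Res_b(d\log f_p\wedge\theta_p),\qquad \la_i:=\sum_{b\subset C_i}\ep_bc_b .
\]
These are independent of the choices. We call $(r,\la)$ the {\it period} of $\Si_A$. Let $\cP(N)$ be the space of complex vectors $(r,\la)$ such that
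\begin{equation}\label{e:P}
\sum_{b\text{ at }p}r_b=0,\qquad r_b=0\text{ if }N_b=0,\qquad
\sum_{b\subset C_i}\ep_br_b=N_i\la_i\text{ if $C_i$ is split}.
\end{equation}
\end{dfn}

\begin{lem}
The period of $\Si_A$ lies in $\cP(N)\otimes\mathfrak m_A$.
\end{lem}
\begin{proof}
The first equation of \eqref{e:P} is reciprocity and the second is clear. On an overlap $d\log f$ is $N_b\,d\log z$ plus a multiple of $d\log t$ plus an exact form. So $r_b=N_ic_b+\ep_b\Res_b(d\log f_i\wedge\theta_i)$, and the third equation follows by summation. For $A=\C$ the number $r_b$ is $N_b$ times the residue of the regular form $\theta_p|_b$, and $-\la_i$ is the sum of the residues of $\theta_i|_{C_i}$. Both vanish.
\end{proof}

\begin{dfn}
Let $T(N)$ be the space of first-order deformations of the spectral curve $\Si$, the surface being allowed to vary. The lifts of $\Si_A$ to $A'$, if any, form up to isomorphism a torsor under $T(N)\otimes I$. The period is an affine function on this torsor.

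Let $E$ be the space of first-order deformations of $S$ together with all the curves $C_i$, such that at each $p\in P$ the branches deform separately. Adding the curves with multiplicities $N_i$ gives a map $E\to T(N)$, whose image we denote by $E(N)$.
\end{dfn}

The period vanishes on $E(N)$. Indeed, reciprocity applied to a single branch gives $r=0$, and the third equation of \eqref{e:P} applied to a single $C_i$ gives $\la_i=0$.

\section{Flops}
In this section $C_i$ is a smooth rational curve. It is split and $C_i^2=-2$. We denote by $e_i$ the multiplicity vector of $C_i$.

For $\la\in\mathfrak m_A$ consider the quadric $\alpha_1\beta_1+\alpha_2\beta_2=\la$, on which $\C^*$ acts with weight $1$ on $\alpha$ and $-1$ on $\beta$. Let $M^+_\la$ and $M^-_\la$ be the quotients of $\{\alpha\ne0\}$ and $\{\beta\ne0\}$, completed along their compact curves. They have the symplectic form $d\Theta$, where $\Theta:=\beta_1d\alpha_1+\beta_2d\alpha_2$. Local primitives are
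\begin{equation}\label{e:prim}
\Theta-\la\,d\log\alpha_j\ \text{ on }M^+_\la,\qquad \Theta+\la\,d\log\beta_j\ \text{ on }M^-_\la .
\end{equation}
So the compact curve has period $\la$ in $M^+_\la$ and $-\la$ in $M^-_\la\cong M^+_{-\la}$.

\begin{lem}\label{l:model}
The completion of $S_A$ along $C_i$ is symplectically isomorphic to $M^+_{\la_i}$.
\end{lem}
\begin{proof}
For $A=\C$ the formal neighbourhood of a $(-2)$-curve is that of the zero section of $T^*\mathbb P^1$. After scaling the fibres the two symplectic forms agree along the curve. Moser's argument, with the primitive given by the Euler field, makes them equal. Since $H^1(\O)=H^2(\O)=0$ on $M_0^+$, the symplectic lifts through a small extension form a torsor under $\mathbb H^2(\Om^{\ge1})\otimes I=H^2_{\rm dR}\otimes I\cong I$. The surfaces $M^+_\la$ realize every lift of the period, and hence every lift.
\end{proof}

Suppose from now on that $\kappa:=-\Si\cdot C_i$ is positive.

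\begin{lem}\label{l:remove}
If $\la_i=0$ then $C_i$ has a unique deformation $C_{i,A}\subset S_A$. The map $\Si_A\mapsto\Si_A-C_{i,A}$ is then a bijection between the spectral curves on $S_A$ of multiplicities $N$ and $N-e_i$. It preserves periods.
\end{lem}
\begin{proof}
By Lemma \ref{l:model} we can take $C_{i,A}=\{\beta=0\}$. It is unique because its normal bundle is negative. The equation of $\Si_A$ restricts on it to a section of $\O(-\kappa)$, which must vanish. Finally $r$ is additive, and it is zero for $C_{i,A}$ by reciprocity.
\end{proof}

\begin{dfn}
Let $\cB_k$ be the module of functions of weight $-k$ on the quadric, completed at the origin. For $k\ge0$ we have $\cB_k=H^0(M^-_\la,\O(k))$ and $\cB_k\subseteq H^0(M^+_\la,\O(-k))$, with equality for $k=0,1$. These statements are elementary for $A=\C$. They follow in general by flatness and by the vanishing of $H^1(\O(k))$ for $k\ge-1$.

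Identify the completion of $S_A$ along $C_i$ with $M^+_\la$. Line bundles on it are determined by their degrees, so the equation of $\Si_A$ is a section $F$ of $\O(-\kappa)$. We call $\Si_A$ {\it floppable} if $F\in\cB_\kappa$.

The {\it flop} of $S_A$ is obtained by replacing the charts $\O_i$ and $\O_p$, $p\in C_i$, by the corresponding charts of $M_\la^-$. The overlap of any other branch at such a $p$ is a completed localization of $\cB_0$, so it is the same for $M^+_\la$ and $M^-_\la$. If $\Si_A$ is floppable then its flop is the divisor defined on $M^-_\la$ by $F$.
\end{dfn}

The algebra $\bigoplus_{k\ge0}\cB_k$ is generated by $H^0(M_\la^+,\O(-1))$ and its Proj is $M^-_\la$. So these notions do not depend on the identification with $M^+_\la$.

Define a linear involution $\sigma_i$ on the vectors $(r,\la)$ as follows. It changes the sign of $\la_i$. Further, for every branch $c\subset C_i$ and every other branch $b\subset C_j$ at the same point, with intersection number $b\cdot c$, it adds
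\begin{equation}\label{e:sigma}
\ep_cN_b(b\cdot c)\la_i\ \text{ to }r_b,\qquad-\ep_cN_b(b\cdot c)\la_i\ \text{ to }r_c,\qquad\ep_b\ep_c(b\cdot c)\la_i\ \text{ to }\la_j,
\end{equation}
the last only if $C_j$ is split.

\begin{lem}\label{l:flop}
\begin{itemize}
\item[\rm(i)] If $\la_i=0$ then $\Si_A$ is floppable if and only if it contains $\kappa C_{i,A}$, and its flop is $\Si_A-\kappa C_{i,A}\subset S_A$. In particular $\Si$ is floppable if and only if $N_i\ge\kappa$.
\item[\rm(ii)] Being floppable defines a closed subscheme of the base.
\item[\rm(iii)] Let $N_i\ge\kappa$. The flop is an equivalence, compatible with base change, between the floppable spectral curves of multiplicity $N$ and all the spectral curves of multiplicity $N-\kappa e_i$. It acts on periods by $\sigma_i$.
\item[\rm(iv)] A spectral curve over $\C[[s]]$ with $\la_i\ne0$ is floppable.
\end{itemize}
\end{lem}
\begin{proof}
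(i) For $\la=0$ we can write $\beta=w(-\alpha_2,\alpha_1)$ on $M_0^+$, where $w=0$ defines $C_{i,A}$. This identifies $M^+_0$ with $M^-_0$ over $\cB_0$, and $\cB_\kappa$ with the sections divisible by $w^\kappa$.

(ii) Trivializing $\O(-\kappa)$ at some $p\in C_i$ embeds its sections in $\O_p\otimes A$. The map $\cB_\kappa\to\O_p\otimes A$ of flat $A$-modules is injective modulo $\mathfrak m_A$, so its cokernel is free. The condition is the vanishing of the image of $F$ in this cokernel.

(iii) A spectral curve of multiplicity $N-\kappa e_i$ has degree $\kappa$ on $C_i$. Identify the completion of its surface with $M^-_\la$. Its equation then lies in $\cB_\kappa$ and defines a floppable divisor on $M^+_\la$. This is the inverse construction.

To compute the period choose $\alpha$ so that $\alpha_1\ne0$ at $p$. Then $\beta_2\ne0$ at the corresponding point of $M^-_\la$. By \eqref{e:prim} the flop adds $\ep_c\la_i\,d\log(\alpha_1\beta_2)$ to $\theta_p$. Modulo $\mathfrak m_A$ the function $\alpha_1\beta_2$ is a local equation of $C_i$, so it has order $b\cdot c$ along $b$. This gives the changes of $r_b$ and $\la_j$. The change of $r_c$ follows from \eqref{e:P}.

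(iv) Over $\C[[s]]$ the quadric is a Cohen--Macaulay fourfold in which $\{\alpha=0\}$ has codimension two. So functions extend across $\{\alpha=0\}$. By the theorem on formal functions, $H^0(M^+_\la,\O(-\kappa))=\cB_\kappa$.
\end{proof}

\section{Nef Spectral Curves}
We first compute $T(N)/E(N)$ for arbitrary $N$. Put $\cN:=\O_\Si(\Si)$. Let $\cN_0\subseteq\cN$ be the subsheaf of variations $\delta f$ which come from moving the branches separately. At $p$, where $f=\prod f_b^{N_b}$, it is generated by the $f/f_b$ with $N_b>0$. Put $\cQ:=\cN/\cN_0$.

On an overlap choose coordinates with $f=z^{N_b}$ and $\om=dz\wedge dt$. The fields $a(t)\partial_z$ are symplectic, and $a\partial_zf=N_baz^{N_b-1}$. Hence:
\begin{equation}\label{e:reglue}\parbox{10cm}{
By changing a lift of $h_b$ we can change the discrepancy between lifts of $f_p$ and $f_i$ by any section of $\cN_0\otimes I$ on the overlap.}
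\end{equation}

\begin{lem}\label{l:tangent}
The variations $\delta f$ and the $\la_i$ with $N_i=0$ define an isomorphism
\[T(N)/E(N)\cong H^0(\Si,\cQ)\oplus\C^{\{i:N_i=0\}}.\]
The period map $T(N)\to\cP(N)$ is surjective.
\end{lem}
\begin{proof}
The map is well defined because $\cN_0$ contains the derivatives of $f$. Given a section of $\cQ$, lift it on the charts and apply \eqref{e:reglue}. If $N_i=0$, regluing by $t^{-1}\partial_z$ changes $\la_i$ and nothing else. So the map is surjective. An element of its kernel moves the branches of $\Si$ separately, and by Lemma \ref{l:model} the curves with $N_i=0$ deform too. So the kernel is $E(N)$.

If the forms $\om_p$ are kept fixed then integration by parts gives $r_b=-\Res_b(\delta f\,\om_p/f)$. The dualizing module of a reduced curve contains forms with arbitrary residues of sum zero. So any admissible $(r_b)$ at $p$ comes from some $\delta f$ divisible by $f/f_\red$. This $\delta f$ is a section of $\cQ$ supported at $p$, which proves the last statement.
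\end{proof}

We call $N$ {\it nef} if $\Si\cdot C_i\ge0$ for every $i$. Recall that an effective divisor is {\it $1$-connected} if $D_1\cdot D_2\ge1$ for every non-trivial decomposition $D_1+D_2$ of it. On such a divisor a non-zero section of a numerically trivial line bundle vanishes nowhere \cite[II.12]{BHPV}.

\begin{lem}\label{l:conn}
If $N$ is nef then each connected component of $\Si$ is either $1$-connected or of the form $m\delta$, where $m\ge2$ and $\delta$ is $1$-connected and has degree zero on each of its components.
\end{lem}
\begin{proof}
Suppose $\Si$ connected and write $D_1=\sum x_iN_iC_i$ with $0\le x_i\le1$. Then
\[
D_1\cdot(\Si-D_1)=\sum_ix_i(1-x_i)N_i\,\Si\cdot C_i+\sum_{i<j}(x_i-x_j)^2N_iN_j\,C_i\cdot C_j .
\]
For $0\ne D_1\ne\Si$ this is positive unless the $x_i$ are all equal and $\Si$ has degree zero on its components. In that case take $\delta$ to be the primitive divisor proportional to $\Si$, and apply the same formula to $\delta$.
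\end{proof}

Call $\delta$ {\it twisted} if the orientation cover is non-trivial over it. If $\delta$ is untwisted, change the signs of the forms so that $\ep_b=1$ on $\delta$, and put $\la(\delta):=\sum\delta_i\la_i$. By \eqref{e:P}, if some multiple of $\delta$ deforms to $S_A$ then $\la(\delta)=0$.

\begin{lem}\label{l:ell}
Suppose that $\delta$ is twisted or that $\la(\delta)=0$. Then an equation of $\delta$ extends to a function $\psi$ on the completion of $S_A$ along $\delta$; in the twisted case $\psi$ is an odd function on the orientation cover. It lifts to every lift $S_{A'}$ satisfying the same hypothesis. Every deformation of $m\delta$ in $S_A$ is defined by a monic polynomial in $\psi$ of degree $m$, which in the twisted case is even or odd.
\end{lem}
\begin{proof}
Let $\delta$ be untwisted. Then $\O_\delta(\delta)\cong\om_\delta$ has $h^0=h^1=1$, so it is trivial. We claim that the Hilbert functor of $\delta$ in $S_A$ is smooth over $A$. The obstruction for a small extension of $A$-algebras lies in $H^1(\om_\delta)\otimes I$. Regluing at one branch by $ct^{-1}\partial_z$, $c\in I$, changes both the obstruction and $\la(\delta)$ by non-zero multiples of $c$. Choose $c$ to kill the obstruction. The new surface then has $\la(\delta)=0$, as had the old one. So $c=0$, which proves the claim.

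The Hilbert functor is thus represented by $A[[\psi]]$. As the section of $\O_\delta(\delta)$ vanishes nowhere, the universal curve maps isomorphically onto the completion of $S_A$. This defines $\psi$, compatibly with base change.

If $\delta$ is twisted apply this to the orientation cover. There $\la(\delta)=0$ because the involution reverses $\om$. The involution acts by $-1$ on the tangent space of the Hilbert functor, since $H^0(\O_\delta(\delta))$ is dual to $H^1(K_S|_\delta)=0$. So we can take $\psi$ odd.

Finally, filtering by multiples of $\delta$ shows that $H^0(\O_{m\delta}(m\delta))$ is spanned by the $\psi^{-j}$ with $1\le j\le m$, where $j$ is even in the twisted case. The last statement follows by induction on the length of $A$.
\end{proof}

\begin{prop}\label{p:nef}
Let $N$ be nef. Then every spectral curve over $A$ lifts to $A'$, with any prescribed lift in $\cP(N)\otimes A'$ of its period.
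\end{prop}
\begin{proof}
By Lemma \ref{l:tangent} it is enough to find one lift. The surface $S_A$ lifts by Moser's argument, since every $2$-form on an overlap is exact. The connected components of $\Si$ involve disjoint sets of branches, so we treat them separately.

For a component $m\delta$ choose the lift of $S_A$ so that the hypothesis of Lemma \ref{l:ell} holds. Then lift $\psi$ and the polynomial.

For a $1$-connected component, by \eqref{e:reglue} the obstruction lies in $H^1(\cQ)\otimes I$. By Serre duality $H^1(\cQ)$ is dual to the space of sections of $K_S|_\Si$ which vanish on $\Si_\red$. This space is zero.
\end{proof}

\begin{dfn}
Let $N$ be nef. Let $n(N)$ be the sum, over the connected components $m\delta$ of $\Si$, of $m-1$ for $\delta$ untwisted and $\lfloor m/2\rfloor$ for $\delta$ twisted. Let $m_p$ be the number of branches of $\Si_\red$ at $p$. For a subspace $V\subseteq\cP(N)$ put
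\[
d(N,V):=\tfrac12\Si^2+\#\{i:N_i>0\}-\sum_{p\in P\cap\Si}(m_p-1)+n(N)+\dim V .
\]
\end{dfn}

Let $g_i$ be the arithmetic genus of $C_i$ with its branches separated, and let $T(N)_V\subseteq T(N)$ be the preimage of $V$. We have $\chi(\cN)=\frac12\Si^2$ and $\chi(\cN_0)=\sum_{N_i>0}(g_i-1)$. The duality just used and Lemma \ref{l:ell} give $h^1(\cQ)=n(N)$. Also $\dim\cP(N)=\sum(m_p-1)+\#\{i:N_i=0\}$. So Lemma \ref{l:tangent} implies
\begin{equation}\label{e:dim}
\dim T(N)_V/E(N)=d(N,V)-\textstyle\sum_ig_i .
\end{equation}

\section{Complete Families}\label{s:compl}
The deformations of a threefold will not realize all the elements of $E$. The following weak form of versality is what they do satisfy.

\begin{dfn}
Let $Y$ be the spectrum of a complete Noetherian local $\C$-algebra with residue field $\C$. Let $\Si_Y$ be a spectral curve over $Y$ of multiplicity $N$, with period in a subspace $V\subseteq\cP(N)$. We call $\Si_Y$ {\it $V$-complete} if the following holds. For every $y\in Y(A)$ and every lift $\Si'$ of $y^*\Si_Y$ to $A'$ with period in $V$, there is a lift $y'\in Y(A')$ of $y$ with $y'^*\Si_Y-\Si'\in E(N)\otimes I$.
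\end{dfn}

As the period vanishes on $E(N)$, for $V'\subseteq V$ the restriction of $\Si_Y$ to the preimage of $V'$ is $V'$-complete.

\begin{dfn}\label{d:red}
The {\it reduction} of a pair $(N,V)$ is the following procedure. If $N$ is nef, stop. Otherwise choose $i$ with $\kappa=-\Si\cdot C_i>0$. Then $C_i^2<0$, so $C_i$ is smooth and rational. Replace $(N,V)$ by
\[
(N-e_i,\,V)\ \text{ if $\la_i$ vanishes on $V$},\qquad (N-\kappa e_i,\,\sigma_iV)\ \text{ if it does not},
\]
and repeat. The procedure {\it fails} if at some stage $N$ has a negative entry or $V\not\subseteq\cP(N)$. It terminates because $\sum N_i$ decreases.
\end{dfn}

\begin{thm}\label{t:complete}
Let $\Si_Y$ be $V$-complete. Then $Y$ has an integral closed subscheme whose periods span $V$ if and only if the reduction of $(N,V)$ does not fail. In this case there is a largest such subscheme $Y_V$. It is smooth, and the period map $Y_V\to V$ is a submersion. If the reduction ends with $(N',V')$ then
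\[\dim Y_V=d(N',V')+h-\textstyle\sum_ig_i,\]
where $h$ is the dimension of the preimage of $E(N)$ in the tangent space $T_Y$.
\end{thm}
\begin{proof}
Let $N$ be nef. By Proposition \ref{p:nef} and completeness every $A$-point of $Y$ lifts to $A'$. So $Y$ is smooth. Completeness for $A=\C$ says that $T_Y\to T(N)_V/E(N)$ is surjective. So the period map is a submersion, $Y_V=Y$, and \eqref{e:dim} gives the dimension. In general we use induction on $\sum N_i$. Let $i$ be as in Definition \ref{d:red}.

Suppose that $\la_i$ vanishes on $V$. By Lemma \ref{l:remove} we get over $Y$ a spectral curve $\Si_Y-C_{i,Y}$ with the same period. If $V\not\subseteq\cP(N-e_i)$ then no subscheme of $Y$ spans $V$. Otherwise the new curve is $V$-complete. Indeed, given a lift $\Si'$ of its pull-back, completeness of $\Si_Y$ gives $y'$ with $y'^*\Si_Y=(\Si'+C_{i,A'})+e$ for some $e\in E\otimes I$. Subtracting the deformation of $C_i$ leaves $\Si'+e$.

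Suppose that $\la_i$ does not vanish on $V$. Let $Y^+\subseteq Y$ be the floppable locus. If an integral subscheme $W$ spans $V$ then the arcs $\Spec\C[[s]]\to W$ with $\la_i\ne0$ are dense in $W$. So $W\subseteq Y^+$ by Lemma \ref{l:flop}(iv). By Lemma \ref{l:flop}(i),(iii) this forces $N_i\ge\kappa$ and $\sigma_iV\subseteq\cP(N-\kappa e_i)$.

Under these two conditions the flop of $\Si_{Y^+}$ is $\sigma_iV$-complete. Indeed, take $y\in Y^+(A)$ and a lift $\Si'$ of the flop of $y^*\Si_Y$, with period in $\sigma_iV$. Then $\Si'$ is the flop of a lift $\Si''$ of $y^*\Si_Y$ with period in $V$. Choose $y'\in Y(A')$ with $y'^*\Si_Y=\Si''+e$, $e\in E\otimes I$. The inverse of the flop commutes with base change, so it is an affine map between the torsors of lifts. By Lemma \ref{l:flop}(i) its linear part $T(N-\kappa e_i)\to T(N)$ commutes with the maps from $E$. So $\Si''+e$ is floppable, with flop $\Si'+e$. In particular $y'\in Y^+(A')$.

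In both cases the tangent vectors with image in $E(N)$ are exactly those with the same property for the new family. So $h$ is unchanged, and the induction is complete.
\end{proof}

\section{Conic Charts}\label{s:conic}
Let now $X$ be a Calabi--Yau threefold with $cA$ singularities, and $Z$ its singular locus. Since $H^1(\O_X)=H^2(\O_X)=0$, its infinitesimal deformations are projective and have trivial canonical sheaf. Fix a relative volume form $\Om$ on the formal Kuranishi family.

Let $P\subset Z$ be a finite set, which we enlarge freely, outside which $X$ is locally the product of a disc and a Du Val singularity. Let $C_i$ be the curves in $Z$, of transversal type $A_{N_i-1}$.

\begin{dfn}
Let $\O$ be one of $\O_p,\O_i,\O_b$. A {\it conic chart} over $A$ is an algebra $(\O\otimes A)[[x,y]]/(xy-f)$ with a volume form $d\log x\wedge\om$, where $f$ and $\om$ come from $\O\otimes A$. For $\O=\O_i$ we allow $x,y$ to be the conjugate expressions $x_1\pm\sqrt{u_i}\,x_2$ in the variables $x_1,x_2$, and take $\om=\om_i/\sqrt{u_i}$. {\it Weights} are the eigenvalues of $\xi:=x\partial_x-y\partial_y$.
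\end{dfn}

\begin{lem}\label{l:chart}
The completions of $(X,\Om)$ at each $p\in P$ and along each $C_i^\circ$ are conic charts, with $u_i=1$ if $N_i=2$. A conic chart over $A$ lifts to every local lift, with a volume form, to $A'$. At $p$ all the charts may be taken convergent.
\end{lem}
\begin{proof}
At $p$ the equation is given by hypothesis. Along $C_i^\circ$ the completion is a hypersurface in three variables over $\O(C_i^\circ)$, whose quadratic part has rank at least two. After shrinking $C_i^\circ$ the splitting lemma gives the equation $x_1^2-u_ix_2^2=f_i$. If $N_i=2$ the quadratic part has rank three and is isotropic by Tsen's theorem, so we can take $u_i=1$. In a lift of the equation, the new terms divisible by $x$ or $y$ can be absorbed into $y$ or $x$.

The volume form is now $(1+w)\,d\log x\wedge\om$, where $w$ has no term of weight zero. Solve $\xi\phi=w$ by dividing by the weights, and replace $(x,y)$ by $(xe^\phi,ye^{-\phi})$. In the case of a lift, $w$ and $\phi$ have coefficients in $I$.
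\end{proof}

For $N_i\ge3$ the tangent cone along $C_i$ is a pair of planes. At a branch $b\subset C_i$ we choose $\ep_b=\sqrt{u_i}$ so that $x=0$ is the same plane in the two charts. For $N_i=2$ we put $\ep_b:=1$.

\begin{dfn}
A {\it conic} isomorphism is one which preserves $\Om$ and $\xi$. On an overlap it induces a symplectic isomorphism $h_b$ which matches the ideals $(f)$.

Consider a conic chart over $\O_b\otimes A$. For $k\ge1$ and a $1$-form $\theta$ on $\O_b\otimes A$, each of the closed forms $d(x^k\theta)$, $d(y^k\theta)$ equals $\iota_v\Om$ for a derivation $v$. This holds for every K\"ahler $2$-form on a three-dimensional hypersurface. The derivation $v$ preserves $\Om$ and has weight $\pm k$, so $\exp v$ converges. Let $\Gamma_A$ be the group generated by the products $\prod_n\exp v_n$ for which the corresponding $1$-forms tend to zero $(x,y,z)$-adically.
\end{dfn}

Lifting the forms $\theta$, we see that:
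\begin{equation}\label{e:liftGamma}
\text{$\Gamma_{A'}\to\Gamma_A$ is surjective for every lift of the conic chart.}
\end{equation}

\begin{lem}\label{l:factor}
Let $g$ be the gluing isomorphism, at a branch of $Z$, between the conic charts of a deformation of $(X,\Om)$ over $A$. Then $g=h\gamma$ with $h$ conic and $\gamma\in\Gamma_A$. This factorization can be lifted to any lift of the deformation.
\end{lem}
\begin{proof}
Over $\C$ let $v$ be any derivation of weight $k\ne0$ which preserves $\Om$. By Cartan's formula $k\,\iota_v\Om=-d(\iota_v\om)$. The coefficients of $\iota_v\om$ have weight $k$, so they lie in $x^k\O_b$ or $y^{-k}\O_b$. Thus $v$ is of the kind used to define $\Gamma$.

Let $A=\C$. Both charts are conically isomorphic to $K_b[[x,y,z]]/(xy-z^{N_b})$ with $\om=dz\wedge dt$, so we regard $g$ as an automorphism of this ring. Give $x,y,z$ the degrees $N_b,N_b,2$ and give $K_b$ degree zero. The resulting filtration is preserved by $g$, since it is defined by the middle of the chain of exceptional curves in the minimal resolution. The leading term $g_0$ of $g$ is $K_b$-linear and preserves $\Om$.

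If $N_b\ge3$ then $g_0$ multiplies $x,y,z$ by scalars, by our choice of $\ep_b$; so it is conic. If $N_b=2$ then $g_0\in{\rm SO}_3(K_b)={\rm PGL}_2(K_b)$. It is then the product of a diagonal element, which is conic, and of unipotent triangular elements, which lie in $\Gamma_\C$. So we may assume $g_0$ conic.

Write $g=g_0\exp v$ where $v$ raises the degree and preserves $\Om$. The terms of non-zero weight and lowest degree in $v$ preserve $\Om$ separately. Multiplying $g$ on the right by the exponentials of their negatives removes them. Repeating this in increasing degree gives the factorization.

Suppose that $g=h\gamma$ over $A$ and that $g'$ lifts $g$. Lift $\gamma$ to $\gamma'$. Since $I^2=0$, the weight-preserving part $h'$ of $g'\gamma'^{-1}$ is a conic isomorphism. We have $g'\gamma'^{-1}=h'(1+v)$, where $v$ has coefficients in $I$, preserves $\Om$ and has no term of weight zero. By the first paragraph $1+v\in\Gamma_{A'}$.
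\end{proof}

We now define the spectral curve of the Kuranishi family. At $p\in P$ write $f_p=\prod f_b^{N_b}$ on the central fibre. The branches with $N_b\ge2$ are those of $Z$. For each branch with $N_b=1$ we add a new curve $C_i$, with $N_i=1$ and $u_i=\ep_b=1$. Its normalization is an elliptic curve, whose completed function field at the origin we identify with $K_b$. Gluing all these curves along $P$ by the rings $\O_p/(\prod f_b)$ gives $C$.

On a new chart put $f_i=z$ and $\om_i=dz\wedge d\tau$, where $d\tau$ is an invariant differential. The new $h_b$ exist and lift, because any $(f,\om)$ with $N_b=1$ on an overlap can be brought to the form $(z,dz\wedge dt)$. The other charts and the other $h_b$ are given by Lemmas \ref{l:chart} and \ref{l:factor}. We obtain a spectral curve $\Si_{\Def}$ over the formal germ $\Def(X)$.

\begin{dfn}
For $y\in\Def(X)(A)$ let $X_A$ be the corresponding deformation. Let $\cL$ be the sheaf of isomorphism classes of local lifts of $X_A$ to $A'$. It is a torsor under $T^1_X\otimes I$, where $T^1_X$ is given on the charts by $\O/(f,\partial f)$. Each global section $\ell$ of $\cL$ has an obstruction $o(\ell)\in H^2(X,\Theta_X)\otimes I$ to coming from a global lift. We have $o(\ell+e)=o(\ell)+d_2e$, with $d_2:H^0(T^1_X)\to H^2(\Theta_X)$ the usual map.
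\end{dfn}

\begin{prop}\label{p:section}
Every lift $\Si'$ of $y^*\Si_{\Def}$ defines a global section $\ell(\Si')$ of $\cL$, given on the charts by $xy=f'$ where $f'$ is the equation of $\Si'$.
\end{prop}
\begin{proof}
The gluing of $\Si'$ lifts the conic isomorphism $h$, and $\gamma$ lifts by \eqref{e:liftGamma}. So $g$ lifts. The sections of $\cL$ on the charts thus agree on the overlaps. They glue because $T^1_X$ is coherent.
\end{proof}

\section{Periods and Obstructions}\label{s:per}
By \cite[\S5]{IW} the class group of $xy=\prod f_b^{N_b}$ is generated by the divisors $D_b=\{x=f_b=0\}$, with the single relation $\sum N_bD_b=0$. If there are at least two branches, put
\[F_b:=\{x=f_b^{N_b},\ y=f/f_b^{N_b}\}.\]
This is a smooth surface which meets $Z$ only at $p$, and its class is $-N_bD_b$. So $\Cl(X,p)\otimes\C$ is spanned by the $F_b$ with the single relation $\sum F_b=0$. Since all the $N_i$ are positive, the formula $\langle r,F_b\rangle:=r_b$ identifies $\cP(N)$ with $H^*$. Thus $R\subseteq\cP(N)$.

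A relative volume form over $A$ has a class in $H^3(\,\cdot\,,\C)\otimes A$ on the regular locus, and so it can be integrated over $3$-cycles there.

\begin{lem}\label{l:link}
Let $D$ be a germ of a divisor at $p$ which meets $Z$ only at $p$. For a convergent conic chart over $A$, the integral of $\Om$ over the link of $D$ is $\pm(2\pi\sqrt{-1})^2\langle r,D\rangle$, with a universal sign.
\end{lem}
\begin{proof}
Every $3$-cycle in the regular locus can be moved off the curve $x=y=0$. On $\{x\ne0\}$ and $\{y\ne0\}$ the form $\Om$ has the primitives $-d\log x\wedge\theta_p$ and $d\log y\wedge\theta_p$. Their difference is $d\log f\wedge\theta_p$. So the integral of $\Om$ is that of $d\log f\wedge\theta_p$ over the Mayer--Vietoris boundary of the cycle, projected to the complement of $\{f=0\}$ in a small ball. For the link of $F_b$ this boundary is the torus around the branch $b$, which gives the formula.

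At a point of $Z\setminus P$ the complement of $\{f=0\}$ has no second homology, so all the local integrals vanish. Let $L$ be the link of $p$ in $X$. The kernel of $H_3(L\setminus Z)\to H_3(L)$ is generated by small cycles near points of $Z\setminus P$. So the integral depends only on the class in $H_3(L)$, and it vanishes for principal divisors. The lemma follows by linearity.
\end{proof}

This shows that $r$ is, up to a constant factor, the map of the introduction. Let $\pi:\tilde X\to X$ be a projective resolution which is an isomorphism over $X^\reg$. By \cite[Theorem 1.4]{GKKP}, contraction with $\Om$ gives $\Theta_X\cong\pi_*\Om^2_{\tilde X}$. So there is a map $\pi^*:H^2(X,\Theta_X)\to H^2(\tilde X,\Om^2_{\tilde X})$.

\begin{lem}\label{l:obs}
Let $\ell$ be a global section of $\cL$. Represent it at each $p\in P$ by a convergent conic chart lifting that of $X_A$, and let $r'\in H^*\otimes A'$ be formed from these charts. Then $\pi^*o(\ell)=0$ if and only if $r'\in R\otimes A'$.
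\end{lem}
\begin{proof}
As $H^2(\O_{\tilde X})=0$, the class $\pi^*o(\ell)$ vanishes if and only if it pairs to zero with every divisor. It is enough to consider the exceptional divisors, and the strict transforms of the divisors $D$ on $X$ for which $D\cap Z$ is finite. Enlarge $P$ so that it contains $D\cap Z$ and the points to which divisors are contracted. The new points have one branch and contribute nothing to $r'$.

Cover $X$ by small open sets $U_j$ such that each $p\in P$ lies in the closure of only one of them, $U_p$. Choose lifts $(U_j,\Om_j)$ representing $\ell$. Outside $P$ the singularities are quotient singularities, so every function is locally a divergence. We can therefore choose the isomorphisms on the overlaps to preserve the volume forms. Then $o(\ell)$ is represented by a cocycle $(o_{jkl})$ of closed $2$-forms which vanishes near $P$. A partition of unity turns it into a closed $4$-form $\rho$ on $\tilde X$, whose class has $(2,2)$ part $\pi^*o(\ell)$.

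The cocycle restricts to zero on every exceptional divisor. Indeed, such a divisor either lies over $P$, or has rational curves as its general fibres over a curve in $Z$. So the exceptional divisors pair to zero.

Over $X^\reg$ choose a $C^\infty$ trivialization of $X_A$, and lift it on each $U_j$. The $\Om_j$ become closed $A'$-valued $C^\infty$ forms. The gluing maps become $1+v_{jk}$, for $C^\infty$ vector fields $v_{jk}$ with coefficients in $I$. Put $\eta_{jk}:=\iota_{v_{jk}}\Om$. Up to signs, $\Om_k-\Om_j=d\eta_{jk}$ and the \v Cech coboundary of $\eta$ is $(o_{jkl})$. So $(o_{jkl})$ is the coboundary of $(\Om_j,\eta_{jk})$ in the \v Cech--de Rham complex. The same partition of unity now gives a $3$-form on $X^\reg$ which equals $\Om_p$ near each $p$ and whose differential is $\pm\rho$. By Stokes' theorem and Lemma \ref{l:link},
\[\int_D\rho=\pm(2\pi\sqrt{-1})^2\langle r',D\rangle.\qedhere\]
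\end{proof}

\begin{lem}\label{l:ker}
The kernel of $\pi^*$ is contained in the image of $E\to H^0(T^1_X)\xrightarrow{d_2}H^2(\Theta_X)$.
\end{lem}
\begin{proof}
By the Leray spectral sequence the kernel is the image of $H^0(R^1\pi_*\Om^2_{\tilde X})$. Let $j:X^\reg\to X$ be the inclusion. Both $R^1\pi_*\Om^2_{\tilde X}$ and $T^1_X$ map to $R^1j_*\Theta_{X^\reg}$, compatibly with the differentials into $H^2(\Theta_X)$. So it is enough to show that the image $\mu$ in $R^1j_*\Theta_{X^\reg}$ of a section of $R^1\pi_*\Om^2_{\tilde X}$ comes from $E$.

Near a point of $Z\setminus P$ write $X$ as a finite quotient of a ball $U$. The pull-back of $\mu$ extends to a smooth modification of $U$. Pushing it forward as a current, we see that it comes from $H^1(U,\Om_U^2)=0$. So $\mu$ vanishes outside $P$.

Let now $U$ be a small Stein neighbourhood of $p\in P$ in $X$. Then $\mu$ comes from $H^1(U\setminus p,\Theta_X)$. As $X$ has depth three, the sequence $0\to\Theta_X\to\O_X^4\to\O_X\to T^1_X\to0$ identifies this group with the sections of $T^1_X$ supported at $p$. So $\mu$ is the class of a first-order deformation $xy=f+\delta f$, where $\delta f$ lies in $(f,\partial f)$ outside $p$. In particular $\delta f/f=q/f_\red$ for some holomorphic $q$.

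On the cover $\{x\ne0\},\{y\ne0\}$ the class $\mu$ is given by the cocycle $\pm(\delta f/f)\xi$, that is, by the $2$-form $\pm q\om/f_\red$. Restrict it to $F_b\setminus p$. The restriction extends to a resolution of the strict transform of $F_b$, on which $H^1(\Om^2)=0$. So it vanishes, which means that $q\in(f_b,f_\red/f_b)$. This holds for every $b$. Hence $q\equiv\sum q_bf_\red/f_b$ modulo $f_\red$ for some $q_b$, and so $\delta f\in\cN_0$. If there is only one branch this conclusion is immediate.

Now move each branch at each $p$ accordingly, leave the charts $\O_i$ unchanged, and reglue by \eqref{e:reglue}. The result is an element of $E$ with image $\mu$.
\end{proof}

\begin{thm}\label{t:R}
The period of $\Si_{\Def}$ lies in $R$, and $\Si_{\Def}$ is $R$-complete.
\end{thm}
\begin{proof}
The first statement is Lemma \ref{l:obs} applied to global lifts, for which $o(\ell)=0$.

Let $\Si'$ be a lift of $y^*\Si_{\Def}$ with period in $R$. At $p$ represent $\ell(\Si')$ by a convergent conic chart. Its equation differs from that of $\Si'$ by an element of $(f,\partial f)\otimes I\subseteq\cN_0\otimes I$. Its $2$-form differs from that of $\Si'$ by a regular form with coefficients in $I$. Neither difference affects $r$. So $\pi^*o(\ell(\Si'))=0$ by Lemma \ref{l:obs}.

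By Lemma \ref{l:ker} there is $e\in E\otimes I$ with $o(\ell(\Si'+e))=0$. So $\ell(\Si'+e)$ comes from a global lift of $X_A$, which by versality is induced by a lift $y'$ of $y$. The curves $y'^*\Si_{\Def}$ and $\Si'+e$ define the same section of $\cL$. Their difference therefore has $\delta f\in(f,\partial f)$ on every chart. It lies in $E(N)\otimes I$ by Lemma \ref{l:tangent}.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{s:pf}

\begin{proof}[Proof of Theorem \ref{main2}]
By Theorem \ref{t:R} the restriction of $\Si_{\Def}$ to $r^{-1}(V)$ is $V$-complete. Apply Theorem \ref{t:complete} to it. An irreducible component which spans $V$ is contained in $\Def_V(X)$ and so equals it. Note also that the number $h$ is independent of $V$, because the period vanishes on $E(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The irreducible components of an analytic germ correspond to those of its completion, so we can work formally. We have $H^0(\Theta_X)=H^0(\Om^2_{\tilde X})=0$. The Kuranishi family is therefore universal, and $G$ acts on it. By averaging we can suppose that $G$ acts on $\Om$ by a character. By Lemma \ref{l:link} the map $r$ is then equivariant up to this character.

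Let $W$ be an irreducible component of $\Def(X)^G$, and $V$ the subspace it spans. Then $V$ is $G$-invariant, and by maximality so is $\Def_V(X)$. The fixed locus of a finite group on a smooth germ is smooth. Since $W\subseteq\Def_V(X)^G\subseteq\Def(X)^G$, we conclude that $W=\Def_V(X)^G$ is smooth.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
By a theorem of Reid (see \cite{Amb}) a general member of $|-K_Y|$ is a K3 surface with Du Val singularities. On it $|-2K_Y|$ has no base points \cite{SD}. As $H^1(Y,-K_Y)=0$, the same is true on $Y$.

Let $X\to Y$ be the double cover branched along a general $D\in|-2K_Y|$, with covering group $G$. The divisor $D$ meets the singular locus transversally, at points where $Y$ is the product of a disc and an $A_n$ singularity. So $X$ is a Calabi--Yau threefold with $cA$ singularities. Its $G$-equivariant deformations are the deformations of $(Y,D)$. Since $H^1(Y,\O_Y)=H^1(Y,-2K_Y)=0$, the map $\Def(X)^G\to\Def(Y)$ is smooth. The corollary now follows from Theorem \ref{main1}.
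\end{proof}

\section{Proof of Theorem \ref{main3}}\label{s:ex}
For $(e_1,e_2)\in\C^2$ let $B_{e_1,e_2}$ be the $\mathbb P^1$ bundle over $\mathbb P^1$ glued by
\[t'=1/t,\qquad z'=t^3z+e_1t+e_2t^2 .\]
This is the versal deformation of the Hirzebruch surface $B=\mathbb F_3$, whose negative section is $\{z=0\}$. The other fibres are isomorphic to $\mathbb F_1$. Let $\cY$ be the scheme of quadruples $(e_1,e_2,f,g)$ where $f$ and $g$ are sections of $-4K$ and $-6K$ on $B_{e_1,e_2}$. Over $\cY$ we have the family of Weierstrass models $y^2=x^3+fx+g$.

On $B$ take $f=0$ and $g=z^5(g_5(t)+zq)$. Here $g_5$ has degree nine, with a double zero at $t=0$ and otherwise simple zeros, and $q$ is general in its base point free linear system. Let $X$ be the corresponding Weierstrass model. Its singularities are
\[y^2=x^3+z^5,\qquad y^2=x^3+z^5t,\qquad y^2=x^3+z^5(z+t^2).\]
The first is canonical. The other two are canonical outside the origin, and weighted homogeneous with the sum of the weights greater than the degree. So they are canonical too, and $X$ is a Calabi--Yau threefold.

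\begin{lem}\label{l:weier}
The classifying map from the germ of $\cY$ to $\Def(X)$ is smooth.
\end{lem}
\begin{proof}
Let $\phi:X_A\to B_A$ be a Weierstrass model over $A$, and $X_{A'}$ a lift of $X_A$. Choose a lift $B_{A'}$. The obstruction to lifting $\phi$ lies in $H^1(X,\phi^*\Theta_B)\otimes I$. We have $R^1\phi_*\O_X=K_B$ and $H^0(\Theta_B\otimes K_B)=H^0(\Om^1_B)=0$. So the obstruction comes from $H^1(B,\Theta_B)\otimes I$, and we remove it by changing $B_{A'}$. The zero section lifts because $H^1(B,K_B)=0$. So $X_{A'}$ is a Weierstrass model over $B_{A'}$. As $H^1(\O_B)=0$, it is defined by lifts of $f$ and $g$.
\end{proof}

Take $(e_1,e_2)=(e\tau,e)$ with $e\ne0$, and put $w:=(t-\tau)z$. Near $t=\infty$ the function $(t-\tau)^2(w+e)$ is a fibre coordinate. It follows that $H^0(-mK)$ has the basis
\[
(t-\tau)^{-k}\,w^{\,l}\,(w+e)^{n_k}\,(\partial_t\wedge\partial_z)^m,\qquad n_k:=\max\{0,\lceil(m-k)/2\rceil\},
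\]
where $k\in\mathbb Z$ and $\max\{0,k\}\le l\le2m-n_k$. At $e=0$ these become the monomials $(t-\tau)^az^j$ of $H^0(B,-mK_B)$ with $a+j\ge m$. They remain independent, and they span the sections which vanish to order at least $m$ at $(t,z)=(\tau,0)$.

Taking $m=4,6$ we get a vector bundle $T$ over the $(e,\tau)$ plane and a morphism $\nu:T\to\cY$ which is an isomorphism over $\{e_2\ne0\}$. The point of $T$ with $e=\tau=0$ and with the $f,g$ above maps to the point defining $X$. The map $\nu$ is finite there, because on that fibre $\tau$ has to be a zero of $g_5$. So the image of the germ of $T$ is an irreducible component $\cY_1$ of the germ of $\cY$, and $\nu$ is its normalization. A general point of $\cY_1$ gives a general Weierstrass model over $\mathbb F_1$, which is smooth.

Now perturb $g_5$ so that it has simple zeros at $t=\pm\varepsilon$. The two points $(e,\tau,f,g)=(0,\pm\varepsilon,0,g)$ of $T$ have the same image. So $\nu$ is not injective in any neighbourhood of our point, and $\cY_1$ is not normal. By Lemma \ref{l:weier}, neither is the corresponding component of $\Def(X)$. \qed

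\section{Remarks on Theorem \ref{main2}}\label{s:rmk}
We work out the reduction in the simplest obstructed case.

\begin{ex}
Let $X$ be $\mathbb Q$-factorial, so that $R=H^*$. Suppose that its singular locus is a smooth rational curve of transversal type $A_{n-1}$, and that the only points where it is not a product are $k$ points $xy=z^nt$. Then $R=\C^k$, with coordinates $r_1,\dots,r_k$ whose signs we choose so that $\la=(r_1+\dots+r_k)/n$. The degree of $\Si$ on the curve is $k-2n$.

If $k\ge2n$ then $\Def(X)$ is smooth. Let $k<2n$. If $\la$ vanishes on $V$, the reduction lowers $n$ to $\lfloor k/2\rfloor$. If not, it is a single flop, which replaces $n$ by $k-n$. So $\Def(X)_\red$ is the union of at most two smooth germs:
\begin{itemize}
\item[(i)] the germ which spans $\{\la=0\}$, for which $d=\lfloor k^2/4\rfloor+k$;
\item[(ii)] for $k\ge n$, a germ on which $\la$ is not identically zero, for which $d=n(k-n)+k+1$. It spans $R$ if $k>n$, and the line $r_1=\dots=r_k$ if $k=n$.
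\end{itemize}
For $k=2n-1$ the first germ is a hypersurface in the second, by Lemma \ref{l:flop}(i). Thus $\Def(X)$ is reducible exactly when $n\le k\le2n-2$. It has then two components, whose dimensions differ by $\lfloor(2n-k)^2/4\rfloor-1$.

The threefold of \cite{Gr1} has the singularities of the case $n=k=2$, and two components of equal dimension. In general (i) and (ii) match the non-baryonic and baryonic Higgs branches of ${\rm SU}(n)$ gauge theory with $k$ flavours \cite{APS}.
\end{ex}

We have not determined the nilpotent structure of $\Def(X)$. Nor do we know whether Theorem \ref{main1} holds for compound Du Val singularities of types $cD$ and $cE$; the threefold of \S\ref{s:ex} has points which are not compound Du Val. In that example the normalization of the component is still smooth. It is natural to ask whether this is so for every Calabi--Yau variety with canonical singularities.

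\end{document}
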